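\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\title{Localization of random Lipschitz surfaces\\ and order of three-colourings in dimensions $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the uniform graph homomorphism from $\Z^d$ to $\Z$, with zero boundary values, has bounded variance in every dimension $d\ge3$. Earlier results required the dimension to be sufficiently high. It follows that proper three-colourings of $\Z^d$ have long-range order for all $d\ge3$, which settles the zero-temperature case of Koteck\'y's conjecture on the cubic lattice. We also show that the three-state Potts antiferromagnet has several periodic Gibbs states at small positive temperatures for $d\ge3$, that the hammock potential has a translation-invariant Gibbs state for $d\ge3$, and that the Ising model has no roughening transition for $d\ge4$. The proofs rest on the comparison of scales behind the sliding-scale infrared bound of Aizenman and Duminil-Copin. We derive this comparison from reflections through sites alone, so that it applies to models with hard constraints.
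\end{abstract}

\section{Introduction}

This paper deals with two groups of questions. The first asks whether a random surface over $\Z^d$ stays within a bounded distance of its boundary values. The second asks whether certain spin systems break a symmetry of the lattice. Both depend on the size of long-wavelength fluctuations, and we treat them with a single estimate. We describe the questions first.

\subsection{Random surfaces with hard constraints}

A nearest-neighbour random surface is a real or integer valued function $\varphi$ on $\Z^d$ with formal weight
\[
\exp\Big[-\sum_{x\sim y}U(\varphi_x-\varphi_y)\Big].
\]
For real heights and quadratic $U$, the Fourier mode of momentum $p$ has variance of order $|p|^{-2}$. The variance of a single height is then comparable to $\int dp/|p|^2$, which is finite exactly when $d\ge3$. In that case the surface is called \emph{localized}.

Localization in $d\ge3$ is expected for every reasonable even potential. Brascamp, Lieb and Lebowitz \cite{BLL} proved it for a class that includes the uniformly convex potentials, and much larger classes were reached by Magazinov and Peled \cite{MagPel} and by Sellke \cite{Sel}. These arguments use the energy cost of small gradients. They leave out the \emph{hammock potential} singled out in \cite{BLL}, for which $U$ vanishes on $[-1,1]$ and is infinite elsewhere. The hammock surface is a uniformly chosen Lipschitz function. It is known to delocalize in two dimensions \cite{MilPel}.

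The basic integer valued model of this kind is the uniform \emph{graph homomorphism} \cite{BHM}, in which neighbouring heights differ by exactly one. On $\Z^2$ it is the height function of square ice, and its variance diverges logarithmically \cite{CPST,DHLRR}. Following work on the hypercube that began with Kahn \cite{Kah}, Peled \cite{Pel} proved that it is localized on $\Z^d$ when $d$ is sufficiently large. His proof is a contour argument in which $1/d$ serves as the small parameter. Localization has been expected for all $d\ge3$, see \cite{Pel,CPST}, but in a fixed dimension the model has no parameter to tune. To our knowledge the low dimensions, and $d=3$ in particular, have remained open.

\subsection{Statement of the main result}

Call a vertex of $\Z^d$ even or odd according to the sum of its coordinates, and let $B_n=[-n,n]^d\cap\Z^d$. For a finite set $\Lambda\subset\Z^d$, let $\P_\Lambda$ be the uniform measure on the functions $h:\Z^d\to\Z$ such that
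\[
|h_x-h_y|=1\ \text{ for all }x\sim y,\qquad h_x=0\ \text{ for all even }x\notin\Lambda .
\]
Odd vertices with no neighbour in $\Lambda$ simply receive independent uniform values $\pm1$. This definition includes the usual zero boundary condition on a domain with even boundary.

\begin{theorem}[Localization of homomorphisms]\label{thm:hom}
For every $d\ge3$ there is $C=C(d)$ such that
\[
\E_\Lambda[h_x^2]\le C\qquad\text{for all finite }\Lambda\subset\Z^d\text{ and all }x\in\Z^d .
\]
As $\Lambda\nearrow\Z^d$, the measures $\P_\Lambda$ converge to a Gibbs measure $\P$ that is invariant under the parity-preserving automorphisms of $\Z^d$.
\end{theorem}

For general Lipschitz surfaces we obtain localization in its infinite-volume form. Let the heights lie in $\R$, or in $M^{-1}\Z$ for an integer $M\ge1$. A Gibbs measure is now a law on functions with $|\varphi_x-\varphi_y|\le1$ for $x\sim y$ under which, given the values outside a finite set, the values inside are uniformly distributed over the possible extensions.

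\begin{theorem}[Lipschitz surfaces]\label{thm:lip}
Let $d\ge3$. Each of these models has a translation-invariant Gibbs measure with $\Var(\varphi_0)\le C(d)$. The constant does not depend on $M$.
\end{theorem}

We do not prove a uniform bound under zero boundary conditions for the models of Theorem~\ref{thm:lip}. That step uses a monotonicity property which we have only for homomorphisms.

\subsection{The perspective of spin systems}

The three-state Potts antiferromagnet assigns colours $c_x\in\Z/3\Z$ with formal weight $\exp[-\beta\sum_{x\sim y}\mathbf 1(c_x=c_y)]$. At $\beta=\infty$ it is the uniform proper three-colouring. Any order in this model is of entropic origin: if one sublattice favours one colour, the other is free to choose between the remaining two. Such order was observed numerically on $\Z^3$ in \cite{BGJ,WSK}. Koteck\'y \cite{Kot} conjectured that it occurs once the dimension is large enough, possibly already for $d=3$.

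In sufficiently high dimensions the conjecture was proved at zero temperature by Peled \cite{Pel} and by Galvin, Kahn, Randall and Sorkin \cite{GKRS}, and at low temperature by Feldheim and Spinka \cite{FelSpi}. See \cite{PelSpi} for more colours. The next two results hold in every dimension $d\ge3$.

\begin{theorem}[Long-range order of three-colourings]\label{thm:col}
Let $d\ge3$. Consider the uniform proper three-colouring of $\Z^d$ in which all even vertices outside $B_n$ have colour $0$. As $n\to\infty$ its law converges, and in the limit
\[
\P[c_x=0]>\tfrac13\ \text{ for even }x,\qquad \P[c_x=0]<\tfrac13\ \text{ for odd }x .
\]
Permuting the colours and the two sublattices thus gives six distinct Gibbs measures, each invariant under even translations.
\end{theorem}

\begin{theorem}[Positive temperature]\label{thm:potts}
For every $d\ge3$ there is $\beta_0<\infty$ such that, for $\beta_0<\beta<\infty$, the three-state Potts antiferromagnet on $\Z^d$ has more than one Gibbs measure invariant under even translations.
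\end{theorem}

Theorem~\ref{thm:potts} establishes a phase transition at positive temperature. It gives no value for $\beta_0$, and it does not describe the coexisting states.

A related question concerns the ferromagnetic Ising model. Write $x=(y,z)\in\Z^{d-1}\times\Z$. Let $\langle\cdot\rangle^\pm_{\Lambda,\beta}$ be the zero-field state in a finite set $\Lambda$, with boundary spins $+1$ where $z\ge1$ and $-1$ where $z\le0$. Dobrushin \cite{Dob} showed that for $d\ge3$ and large $\beta$ the resulting interface is rigid. Van Beijeren \cite{vB} extended this to $\beta>\beta_c(d-1)$. For $d=3$ the interface is believed to become rough before $\beta$ decreases to $\beta_c(3)$. For $d\ge4$ it is expected to stay rigid throughout the ordered phase, as it does in effective interface models \cite{BFL}. We confirm the latter.

\begin{theorem}[No roughening for $d\ge4$]\label{thm:ising}
Let $d\ge4$ and $\beta>\beta_c(d)$. There are $z_0\ge1$ and $\kappa>0$ such that
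\[
\langle\sigma_{(y,z_0)}\rangle^\pm_{\Lambda,\beta}=-\langle\sigma_{(y,1-z_0)}\rangle^\pm_{\Lambda,\beta}\ge\kappa
\]
for every $y$ and every finite $\Lambda$ that is symmetric under $z\mapsto1-z$. In particular, no limit of these states is translation invariant.
\end{theorem}

\subsection{An infrared bound without Gaussian domination}

The standard way to compare a spin system with the free field is the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}. It is proved through Gaussian domination, which requires a quadratic term in the interaction. A hard constraint has no such term.

In their proof of marginal triviality, Aizenman and Duminil-Copin \cite{ADC} had to run a multi-scale analysis without knowing the size of the two-point function. They did so by comparing its values at different scales with one another. Their \emph{sliding-scale infrared bound} \cite[Theorem~5.6]{ADC} says roughly that $|p|^2S(p)$, where $S$ is the Fourier transform of the two-point function, cannot grow as $p$ decreases. It comes from the spectral representations of two kinds of transfer matrices, acting in axial and in diagonal directions. The axial case is older, see \cite{Sok} and the references there, and long-range ferromagnets are treated in \cite{Pan}.

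This is the idea that we take from \cite{ADC}. It suits a Lipschitz surface because the constraint controls the smallest scale, and a comparison of scales then controls all the others. The proof in \cite{ADC} uses three properties of ferromagnets that we cannot assume: positivity of the axial transfer matrix, the Messager--Miracle-Sol\'e inequality, and Gaussian domination, which bounds an error term in the diagonal direction. We replace them by a Harnack inequality in momentum space. It needs only reflection positivity through sites (Definition~\ref{def:RP}), which in a symmetric finite volume is a consequence of the Markov property.

\begin{theorem}\label{thm:poincare}
For $d\ge3$ there is $C=C(d)$ such that every bounded, stationary, reflection-positive real field $(X_x)_{x\in\Z^d}$ satisfies
\[
\E[(X_x-X_y)^2]\le C\,\E[(X_0-X_{e_1})^2]\qquad\text{for all }x,y .
\]
If moreover the variance of the average of $X$ over $B_n$ tends to $0$, then
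\begin{equation}\label{eq:poincare}
\Var(X_0)\le C\,\E[(X_0-X_{e_1})^2].
\end{equation}
\end{theorem}

Heuristically, reflection positivity makes $S$ a mixture of the profiles $1/(k^2+m^2)$ along each line normal to a mirror, where $k$ is the distance to the mirror. Hence $\log S$ varies along such a line at rate at most $2/|k|$. With coordinate mirrors only, this gives $S(p)\lesssim\prod_ip_i^{-2}$, which is not integrable in any dimension. With diagonal mirrors as well, every $p\ne0$ lies at distance of order $|p|$ from $d$ mirrors with independent normals. So $S$ is constant on each scale, up to a bounded factor. The bound $|p|^{-2}$ along an axis then holds in every direction.

\paragraph{Organization of the proof:}
Theorem~\ref{thm:poincare} requires a state that is both stationary and reflection positive for all mirrors at once. No finite volume provides one. For Theorems~\ref{thm:hom}, \ref{thm:lip} and \ref{thm:ising} we confine the surface to a slab and use monotonicity to construct a limit that does not depend on the sequence of domains. A different symmetric sequence can then be chosen for each mirror. The constant in \eqref{eq:poincare} does not depend on the confinement, which is removed at the end. For Theorem~\ref{thm:potts} the required state is supplied by the assumption of uniqueness, which we then contradict.

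\paragraph{Organization of the article:}
Section~\ref{sec:IR} contains the infrared bound. Theorem~\ref{thm:hom} is proved in Section~\ref{sec:hom}, and Theorems~\ref{thm:col} and \ref{thm:potts} in Section~\ref{sec:col}. Sections~\ref{sec:lip} and \ref{sec:ising} extend the argument to Lipschitz surfaces and to the Ising interface. The spectral representation is derived in the Appendix.

\section{The sliding-scale infrared bound}\label{sec:IR}

Throughout, $|\cdot|$ denotes the supremum norm on vectors, $\T^d=(\R/2\pi\Z)^d$ is identified with $(-\pi,\pi]^d$, and $C$ denotes constants that depend on $d$ only.

\subsection{Mirrors and reflection positivity}

Let $\mathcal V=\{e_i\}\cup\{e_i\pm e_j:i\ne j\}$, and for $v\in\mathcal V$ put $v^\vee=2v/(v\cdot v)$. A \emph{mirror} is a hyperplane $\{v\cdot x=k\}$ with $v\in\mathcal V$ and $k\in\Z$. Its reflection
\[
\theta x=x-(v\cdot x-k)\,v^\vee
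\]
is a parity-preserving automorphism of $\Z^d$. Since $v\cdot x$ changes by at most one along an edge, no edge joins the two open sides of a mirror.

\begin{definition}\label{def:RP}
A random field on $\Z^d$ is \emph{reflection positive} for a mirror if its law is invariant under $\theta$ and
\[
\E\big[F\cdot\overline{F\circ\theta}\,\big]\ge0
\]
for every bounded continuous local function $F$ of the field in the closed half-space $\{v\cdot x\ge k\}$. It is \emph{reflection positive} if this holds for every mirror.
\end{definition}

The property is preserved by mixtures, by weak limits, and by applying a fixed continuous function at each site. The following observation is standard \cite{FILS}.

\begin{lemma}\label{lem:RP}
Let $V\subset\Z^d$ be finite and $\theta$-invariant. Suppose that the law of $(X_x)_{x\in V}$ is proportional to
$\prod_{x\sim y}w(X_x,X_y)\prod_x\rho_x(dX_x)$,
where $w\ge0$ is symmetric and $\rho_{\theta x}=\rho_x$. Then it is reflection positive for the mirror of $\theta$.
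\end{lemma}

\begin{proof}
Given the values on the mirror, $F$ and $F\circ\theta$ are independent and identically distributed.
\end{proof}

Boundary values and single-site constraints can be absorbed in the measures $\rho_x$.

We call $G:\Z^d\to\R$ \emph{admissible} if it is positive definite and if, for every mirror through the origin, $G\circ\theta=G$ and
\begin{equation}\label{eq:adm}
\sum_{x,y}f(x)\overline{f(y)}\,G(x-\theta y)\ge0
\end{equation}
for all finitely supported $f:\{v\cdot x\ge0\}\to\mathbb C$. The covariance of a field as in Theorem~\ref{thm:poincare} is admissible. The \emph{spectral measure} of $G$ is the finite positive measure $\mu$ on $\T^d$ with $G(x)=\int e^{ip\cdot x}\mu(dp)$.

\subsection{A Harnack inequality in momentum space}

The next statement is the usual transfer-matrix representation, written so that it covers axial and diagonal mirrors together. Negative eigenvalues are allowed. The proof is in the Appendix.

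\begin{proposition}[Spectral representation]\label{prop:spec}
Let $G$ be admissible and $v\in\mathcal V$. There is a finite positive measure $m$ on $[-1,1]\times\{q\in\R^d:q\cdot v=0\}$ such that, with the convention $0^0=1$,
\begin{equation}\label{eq:spec}
G(x)=\int\lambda^{|v\cdot x|}\,e^{iq\cdot x}\,m(d\lambda,dq)\qquad\text{for all }x\in\Z^d .
\end{equation}
\end{proposition}

Define $s_v(p)=|\sin(p\cdot v^\vee/2)|$ on $\T^d$. Explicitly,
\[
s_{e_i}(p)=|\sin p_i|,\qquad s_{e_i\pm e_j}(p)=\Big|\sin\frac{p_i\pm p_j}2\Big| .
\]
We write $\partial_v=v\cdot\nabla$.

\begin{lemma}\label{lem:harnack}
Let $G$ be admissible and $v\in\mathcal V$. For every smooth $\psi$ with compact support in $\{s_v>0\}$,
\begin{equation}\label{eq:harnack}
\Big|\int\partial_v\psi\,d\mu\Big|\le\int\frac{2|\psi|}{s_v}\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
We have $\lambda^{|n|}=\int e^{ikn}P_\lambda(dk)$, where $P_\lambda$ is a probability measure on $\R/2\pi\Z$. For $\lambda=\pm1$ it is the point mass at $0$ or $\pi$. For $|\lambda|<1$ it has the density
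\[
P_\lambda(k)=\frac1{2\pi}\,\frac{1-\lambda^2}{(\lambda-\cos k)^2+\sin^2k},
\]
which satisfies
\begin{equation}\label{eq:poisson}
\Big|\frac{P_\lambda'(k)}{P_\lambda(k)}\Big|=\frac{2|\lambda\sin k|}{(\lambda-\cos k)^2+\sin^2k}\le\frac2{|\sin k|}.
\end{equation}
By \eqref{eq:spec}, $\mu$ is the image of $P_\lambda(dk)\,m(d\lambda,dq)$ under the map $(k,\lambda,q)\mapsto q+kv$. Also $s_v(q+kv)=|\sin k|$. The values $\lambda=\pm1$ therefore contribute to neither side of \eqref{eq:harnack}. For $|\lambda|<1$, write $(\partial_v\psi)(q+kv)=\frac d{dk}\psi(q+kv)$, integrate by parts over the circle, and apply \eqref{eq:poisson}.
\end{proof}

\subsection{Comparison of scales}

\begin{theorem}[Sliding-scale infrared bound]\label{thm:sliding}
Let $d\ge2$ and let $G$ be admissible. On $\{0<|p|<\pi/2\}$ the spectral measure has a continuous density $S$, and
\begin{equation}\label{eq:sliding}
|p|^2S(p)\le C\,|p'|^2S(p')\qquad\text{whenever }0<|p|\le|p'|\le1 .
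\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: regularity.} Fix $p$ with $0<|p|<\pi/2$, and choose $i$ with $|p_i|=|p|$. Put $v_i=e_i$. For $j\ne i$ put $v_j=e_i\pm e_j$, with the sign chosen so that $|p\cdot v_j|=|p_i|+|p_j|$. These $d$ vectors form a basis of $\R^d$, and
\begin{equation}\label{eq:basis}
s_{v_i}(p)\ge\frac{2|p|}\pi,\qquad s_{v_j}(p)\ge\frac{|p|}\pi\quad(j\ne i).
\end{equation}
By Lemma~\ref{lem:harnack} there are a ball around $p$ and $K<\infty$ such that $|\int\partial_j\psi\,d\mu|\le K\int|\psi|\,d\mu$ for every $j$ and every smooth $\psi$ supported in the ball.

Let $\mu_\varepsilon$ be the convolution of $\mu$ with a nonnegative smooth mollifier of radius $\varepsilon$. On a smaller ball, $|\partial_j\mu_\varepsilon|\le K\mu_\varepsilon$ for all small $\varepsilon$. The supremum of $\mu_\varepsilon$ on that ball is thus at most a fixed multiple of its average, and so it is bounded uniformly in $\varepsilon$. Hence the functions $\mu_\varepsilon$ are uniformly Lipschitz there. It follows that $\mu$ has a locally Lipschitz density $S$ on $\{0<|p|<\pi/2\}$.

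Lemma~\ref{lem:harnack} now reads
\begin{equation}\label{eq:ae}
|\partial_vS|\le\frac{2S}{s_v}\qquad\text{almost everywhere, for every }v\in\mathcal V .
\end{equation}
Together with \eqref{eq:basis}, this gives
\begin{equation}\label{eq:grad}
|\partial_jS(p)|\le\frac{3\pi}{|p|}\,S(p)\qquad\text{almost everywhere, for every }j .
\end{equation}
These inequalities can be integrated along almost every segment in the corresponding direction on which the coefficient is bounded. By continuity of $S$, the integrated form holds on every such segment.

\emph{Step 2: comparison within a scale.} Let $|p|=r\le1$. We join $p$ to $re_1$ within the surface $\{|p'|=r\}$, changing one coordinate at a time. If no coordinate other than the first has modulus $r$, first move $p_2$ to the nearer of $\pm r$. Then move $p_1$ to $r$, and finally move the other coordinates to $0$. The path has length at most $(d+2)r$, so \eqref{eq:grad} gives
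\begin{equation}\label{eq:shell}
e^{-3\pi(d+2)}S(re_1)\le S(p)\le e^{3\pi(d+2)}S(re_1).
\end{equation}

\emph{Step 3: comparison between scales.} The logarithmic derivative of $\tan^2(r/2)$ is $2/\sin r$. By \eqref{eq:ae} with $v=e_1$, the function $r\mapsto\tan^2(r/2)\,S(re_1)$ is therefore nondecreasing on $(0,1]$. Since $r/2\le\tan(r/2)\le r$ on this interval, \eqref{eq:sliding} follows from \eqref{eq:shell}.
\end{proof}

The condition $d\ge3$ enters only in the next statement. Put
\[
D=G(0)-G(e_1),\qquad \overline G_n=\frac1{|B_n|^2}\sum_{x,y\in B_n}G(x-y).
\]

\begin{corollary}\label{cor:IR}
Let $d\ge3$ and let $G$ be admissible. Then, for all $x\in\Z^d$ and $n\ge1$,
\begin{align}
\mu(\T^d\setminus\{0\})&\le CD,\label{eq:mass}\\
G(0)-G(x)&\le CD,\label{eq:vario}\\
0\le\overline G_n-\mu(\{0\})&\le CD/n.\label{eq:block}
\end{align}
\end{corollary}

\begin{proof}
By symmetry $\int\sum_i(1-\cos p_i)\,d\mu=dD$, and so $\mu(\{|p|\ge\frac12\})\le CD$. Averaging \eqref{eq:sliding} over $\frac12\le|p'|\le1$ gives
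\begin{equation}\label{eq:IR}
S(p)\le\frac{CD}{|p|^2}\qquad\text{for }0<|p|\le\tfrac12 .
\end{equation}
This is integrable when $d\ge3$, which proves \eqref{eq:mass}. The bound \eqref{eq:vario} follows, since $G(0)-G(x)=\int(1-\cos p\cdot x)\,d\mu$.

Finally $\overline G_n=\int K_n\,d\mu$, where $K_n(p)=\big||B_n|^{-1}\sum_{x\in B_n}e^{ip\cdot x}\big|^2$. We have $K_n(0)=1$ and $K_n(p)\le\min\{1,C(n|p|)^{-2}\}$. By \eqref{eq:IR}, the contribution of $p\ne0$ is at most
\[
CD\Big(\frac1{n^2}+\int_0^{1/2}\min\{1,(nr)^{-2}\}\,r^{d-3}\,dr\Big)\le\frac{CD}n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Take $G(x)=\Cov(X_0,X_x)$, so that $2D=\E[(X_0-X_{e_1})^2]$. The first claim is \eqref{eq:vario}. Under the additional assumption $\overline G_n\to0$, so $\mu(\{0\})=0$. Then \eqref{eq:mass} gives $G(0)\le CD$.
\end{proof}

\section{Localization of homomorphisms}\label{sec:hom}

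For $H\in\{2,3,\dots\}\cup\{\infty\}$, let $\P^H_\Lambda$ be $\P_\Lambda$ conditioned on $|h_x|\le H$ for all $x$. We shall apply \eqref{eq:poincare} to the field $\xi_x=|h_x|$. Two known properties of the model are needed: the FKG inequality for $\xi$ \cite{BHM}, and the log-concavity of single heights \cite{Kah,She}. Both are also used in \cite{CPST}. We include the proofs because we need them with the confinement.

\subsection{Monotonicity of the absolute value}

A \emph{lower box} is an event of the form $\{\xi_x\le t_x\text{ for all }x\in K\}$, with $K$ finite.

\begin{lemma}\label{lem:FKG}
Under $\P^H_\Lambda$ the field $\xi$ satisfies the FKG inequality. It still does after conditioning on a lower box of positive probability. Given $\xi$, the signs of $h$ on the connected components of $\{\xi>0\}$ are independent and uniform.
\end{lemma}

\begin{proof}
Only the finite set $V$, consisting of the even vertices of $\Lambda$ and their neighbours, matters. The possible values of $\xi$ are the homomorphisms into $[0,H]$ that vanish at the even vertices outside $\Lambda$. They all have the same parity at each vertex, so they are closed under pointwise maximum and minimum.

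The sign of $h$ is constant on each component of $\{\xi>0\}$ and is otherwise unconstrained. Thus $\xi$ has weight $2^{k(\xi)}$, where $k(\xi)$ counts these components in $V$. Odd vertices always have $\xi>0$. So $k(\xi)$ is the number of classes left among the odd vertices of $V$ when, for each even $x$ with $\xi_x>0$, all neighbours of $x$ are merged. A given merger removes no more classes when more mergers have already been made. Hence
\[
k(\xi\vee\xi')+k(\xi\wedge\xi')\ge k(\xi)+k(\xi'),
\]
which is the FKG lattice condition. A lower box is a sublattice, so the condition survives the conditioning.
\end{proof}

For $\Lambda\subset\Lambda'$, the measure $\P^H_\Lambda$ is $\P^H_{\Lambda'}$ conditioned on the decreasing event that $\xi$ vanishes at the even vertices of $\Lambda'\setminus\Lambda$. The law of $\xi$ is therefore stochastically increasing in $\Lambda$. Whenever these laws are tight, in particular when $H<\infty$, they converge to a limit $\Q^H$ that does not depend on the sequence $\Lambda\nearrow\Z^d$.

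\begin{lemma}\label{lem:Q}
Whenever it exists, $\Q^H$ is invariant under parity-preserving automorphisms, reflection positive, and mixing under even translations.
\end{lemma}

\begin{proof}
Invariance follows from the independence of the sequence of domains. For a given mirror, choose symmetric domains and apply Lemma~\ref{lem:RP}.

It suffices to prove mixing for lower boxes $A,A'$ of positive probability, since their indicators span the indicators of all elementary cylinder events. Let $A'_y$ be the translate of $A'$ by an even vector $y$. Let $\Delta$ be a box that contains the support of $A$ and its neighbours. Let $N$ be the event that $\xi$ vanishes at all even vertices outside $\Delta$ within graph distance two of $\Delta$. For $y$ far away and $\Lambda$ large, Lemma~\ref{lem:FKG} and the Markov property of $h$ give
\[
\P^H_\Lambda[A]\le\P^H_\Lambda[A\mid A'_y]\le\P^H_\Lambda[A\mid A'_y\cap N]=\P^H_\Delta[A].
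\]
Let $\Lambda\nearrow\Z^d$, then $y\to\infty$, and then $\Delta\nearrow\Z^d$.
\end{proof}

\subsection{Log-concavity}

\begin{lemma}\label{lem:logconcave}
Fix $x$ and let $\pi(k)=\P^H_\Lambda[h_x=k]$. If $k\ge l+4$, then $\pi(k)\pi(l)\le\pi(l+2)\pi(k-2)$. In particular $\pi(k)\le\pi(k-2)$ for $k\ge2$.
\end{lemma}

\begin{proof}
Let $h,h'$ be allowed configurations with $h_x=k$ and $h'_x=l$. Let $\mathcal C$ be the connected component of $x$ in $\{h-h'\ge4\}$. It is finite and contains no even vertex outside $\Lambda$. The difference $h-h'$ is even and changes by at most two along an edge, so it equals $2$ on the outer boundary of $\mathcal C$. Define
\[
(g,g')=(h'+2,\,h-2)\ \text{ on }\mathcal C,\qquad (g,g')=(h,h')\ \text{ off }\mathcal C .
\]
Both $g$ and $g'$ are homomorphisms. Their values lie between those of $h$ and $h'$, so they are allowed configurations, and $(g_x,g'_x)=(l+2,k-2)$. The map is injective, because $\mathcal C$ is recovered as the component of $x$ in $\{g-g'\le0\}$. This proves the first claim. For the second, take $l=-k$ and use the symmetry $\pi(-j)=\pi(j)$.
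\end{proof}

\subsection{Proof of Theorem~\ref{thm:hom}}

Fix $H<\infty$ and let $\xi$ have law $\Q^H$. Let $X$ be $\xi$ translated by $0$ or by $e_1$, according to an independent fair coin. By Lemma~\ref{lem:Q}, the field $X$ is stationary and reflection positive. Its averages over $B_n$ converge in $L^2$ to the constant $\frac12(\E\xi_0+\E\xi_{e_1})$. Since $|X_0-X_{e_1}|=1$, the inequality \eqref{eq:poincare} gives
\[
\tfrac12\big(\Var(\xi_0)+\Var(\xi_{e_1})\big)\le\Var(X_0)\le C .
\]
So there is $b=b(d)>0$ such that $\Var(\xi_x)\le b^2$ for all $x$ and all $H<\infty$.

We next bound the mean $a=\E\xi_x$. By Chebyshev's inequality, $\xi_x$ lies in $[a-2b,a+2b]$ with probability at least $\frac34$. This interval contains at most $2b+1$ integers with the parity of $x$. Suppose that $a>6b+4$. Then $(0,a-2b)$ contains at least as many such integers. By Lemma~\ref{lem:logconcave}, each of them is at least as likely as any larger value. The interval $(0,a-2b)$ would thus also have probability at least $\frac34$, which is impossible. Hence $a\le6b+4$.

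By monotonicity in the domain, $\E^H_\Lambda[h_x^2]\le b^2+(6b+4)^2$ for every finite $\Lambda$. For fixed $\Lambda$ we have $\P^H_\Lambda=\P_\Lambda$ when $H$ is large. This proves the variance bound.

The laws of $\xi$ under $\P_\Lambda$ are now known to be tight, so $\Q^\infty$ exists. Along an increasing sequence of domains, couple the fields $\xi$ monotonically. Two vertices are connected in the limiting set $\{\xi>0\}$ if and only if they are connected in all sufficiently large domains. Hence $\P_\Lambda$ converges to the measure $\P$ obtained by sampling $\xi$ from $\Q^\infty$ and giving independent uniform signs to the components of $\{\xi>0\}$. This measure inherits the invariance of $\Q^\infty$. It is a Gibbs measure because the specification is local. \qed

\section{Three-colourings and the Potts antiferromagnet}\label{sec:col}

A proper three-colouring $c$ of $\Z^d$, or of a box, lifts to a function $h$ with $h\equiv c\pmod3$ and $|h_x-h_y|=1$ for $x\sim y$. Indeed, the increments are determined by $c$. Their sum around a plaquette is even, divisible by three, and at most four in modulus, so it vanishes. The lift is unique up to adding a multiple of three. We may therefore define the local order parameter
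\[
W_n(c)=\exp\Big[\frac{2\pi i}3\cdot\frac1{|B_n|}\sum_{x\in B_n}h_x\Big],
\]
with $W_n(c)=0$ if $c$ is not proper on $B_n$. It satisfies
\begin{equation}\label{eq:rotate}
W_n(c+1)=e^{2\pi i/3}\,W_n(c).
\end{equation}
In both proofs below, localization makes $W_n$ converge, and \eqref{eq:rotate} then rules out a disordered state.

\subsection{Proof of Theorem~\ref{thm:col}}

If a colouring has colour $0$ at all even vertices outside $B_n$, then its lift is constant on these vertices. The colouring in the theorem is therefore $h\bmod3$ under $\P_{B_n}$, and its law converges by Theorem~\ref{thm:hom}.

\begin{lemma}\label{lem:two}
Under $\P$, the variables $W_n$ converge in $L^2$ to a variable $W$ of modulus one that takes at most two values.
\end{lemma}

\begin{proof}
Consider the even vertices with $\xi>0$ as a site percolation on the even sublattice, where two vertices are adjacent if they share a neighbour in $\Z^d$. It is invariant and ergodic by Lemma~\ref{lem:Q}. It is also insertion tolerant: a value $\xi_x=0$ can always be raised to $2$, and this multiplies the weight $2^{k(\xi)}$ by at least $2^{-2d}$. On an amenable transitive graph, an invariant insertion-tolerant percolation has at most one infinite cluster \cite{BK}, \cite[Chapter~7]{LP}. So $\{\xi>0\}$ has at most one infinite component.

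The finite components carry independent signs, and $\xi_x\in L^2$. Their contribution to the average of $h$ over $B_n$ therefore tends to $0$ in $L^2$. By the ergodic theorem for $\xi$, the contribution of the infinite component tends to a deterministic number multiplied by the sign of that component.
\end{proof}

Under $\P_{B_n}$, consider the connected components of the set of vertices with colour $0$ or $1$. Call a component, and each of its vertices, \emph{anchored} if it contains an even vertex outside $B_n$. In an anchored component the even vertices have colour $0$ and the odd vertices have colour $1$. Every other component is finite, and exchanging $0$ and $1$ on it preserves the measure. Hence
\[
\P_{B_n}[c_x=0]-\P_{B_n}[c_x=1]=\pm\,\P_{B_n}[x\text{ is anchored}],
\]
with the sign $+$ for even $x$ and $-$ for odd $x$. The probability on the right thus converges, to a number $\delta_{\rm even}$ or $\delta_{\rm odd}$ that depends only on the parity of $x$. An anchored vertex of $B_n$ has an anchored neighbour, so these two numbers are both positive or both zero.

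Suppose that they are zero. With probability tending to one, the colours $0$ and $1$ can then be exchanged on all components that meet a given finite set. So the limiting law of $c$ is invariant under the exchange of $0$ and $1$. It is also invariant under the exchange of $1$ and $2$, and hence under $c\mapsto c+1$. By \eqref{eq:rotate}, the law of $W$ is invariant under multiplication by $e^{2\pi i/3}$. This contradicts Lemma~\ref{lem:two}.

Since $\P[c_x=1]=\P[c_x=2]$, we conclude that $\P[c_x=0]$ equals $\frac13+\frac23\delta_{\rm even}>\frac13$ for even $x$, and $\frac13-\frac23\delta_{\rm odd}<\frac13$ for odd $x$. \qed

\subsection{Proof of Theorem~\ref{thm:potts}}

At positive temperature there is no height function. We use instead that the constant in \eqref{eq:block} does not depend on $\beta$, so that absence of order would persist in the limit $\beta\to\infty$. We write $\tau_x$ for the translation by $x$.

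Suppose that, along a sequence $\beta\to\infty$, there is a unique Gibbs measure $\nu_\beta$ invariant under even translations. Then $\nu_\beta$ is invariant under all lattice automorphisms and all permutations of the colours. It is also ergodic under even translations, because its ergodic components are Gibbs measures.

\medskip\noindent\emph{Step 1: $\nu_\beta$ is reflection positive.}
Given $v\in\mathcal V$, consider the bipartite torus
\[
\Z^d\big/\,2N\big(\Z v\oplus(v^\perp\cap\Z^d)\big).
\]
The reflection in $\{v\cdot x=0\}$ acts on it and fixes pointwise the two layers $v\cdot x=0$ and $v\cdot x=N(v\cdot v)$. These layers separate the torus into two halves, which the reflection exchanges. The proof of Lemma~\ref{lem:RP} therefore applies to the Potts measure on the torus. Every limit of these measures as $N\to\infty$ is a translation-invariant Gibbs measure, and so equals $\nu_\beta$.

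\medskip\noindent\emph{Step 2: a bound that is uniform in $\beta$.}
Let $\omega$ be the transposition of two colours $j,j'$. Put $s_x=\mathbf 1(c_x=j)-\mathbf 1(c_x=j')$, and let $\epsilon_x$ be $1$ for even $x$ and $-1$ for odd $x$. Since reflections preserve parity,
\[
G(x)=\epsilon_x\,\nu_\beta[s_0s_x]
\]
is admissible. By ergodicity and colour symmetry, the averages of $\epsilon_xs_x$ tend to $0$. So $\mu(\{0\})=0$, and \eqref{eq:block} gives $\overline G_R\le C/R$ for all $R\ge1$.

We extend this to other observables through the cluster representation of \cite{WSK}. On the torus, condition on the set $\{s\ne0\}$. On this set the variables $\epsilon_xs_x$ form a zero-field Ising ferromagnet, and we sample its Fortuin--Kasteleyn clusters. Then $\E[\epsilon_xs_x\epsilon_ys_y]$ is the probability that $x$ and $y$ lie in the same cluster. Applying $\omega$ on any family of clusters preserves the measure.

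Let $Y=W_n-W_n\circ\omega$. It depends on $B_n$ only, with $|Y|\le2$ and $Y\circ\omega=-Y$. If no cluster meets both $B_n$ and $x+B_n$, then applying $\omega$ on the clusters that meet $B_n$ changes the sign of $Y$ and does not change $Y\circ\tau_x$. Letting $N\to\infty$, we get
\[
\big|\nu_\beta[\,Y\cdot\overline{Y\circ\tau_x}\,]\big|\le4\sum_{y,y'\in B_n}G(x+y-y').
\]
Since $G$ is positive definite, the average of $G(x-x'+z)$ over $x,x'\in B_R$ is at most $\overline G_R$ for every $z$. Hence
\begin{equation}\label{eq:Y}
\nu_\beta\Big[\,\Big|\frac1{|B_R|}\sum_{x\in B_R}Y\circ\tau_x\Big|^2\,\Big]\le\frac{C|B_n|^2}R .
\end{equation}

\medskip\noindent\emph{Step 3: the zero-temperature limit is localized.}
Let $\nu$ be a subsequential limit of $\nu_\beta$. It has all the symmetries of $\nu_\beta$, is reflection positive, and satisfies \eqref{eq:Y}. On a bipartite torus the partition function is at least one. By Jensen's inequality, the expected number of monochromatic edges per vertex is then at most $(\log3)/\beta$. So $\nu$ is supported on proper colourings.

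Let $h$ be the lift with $h_0\in\{0,1,2\}$, and for $\alpha\in\R$ put
\[
G_\alpha(x)=\nu[e^{i\alpha(h_x-h_0)}].
\]
This function is positive definite and invariant under the reflections fixing the origin. It is real by the symmetry $c\mapsto-c$. It satisfies \eqref{eq:adm}, as one sees by taking $F=\sum_xf(x)e^{i\alpha(h_x-h_0)}$ in Definition~\ref{def:RP}. Here $F$ is a local function of the colours in the closed half-space, because that half-space is connected. By \eqref{eq:vario}, $1-G_\alpha(x)\le C(1-\cos\alpha)$. Dividing by $\alpha^2$ and letting $\alpha\to0$ gives
\[
\nu[(h_x-h_0)^2]\le C\qquad\text{for all }x .
\]

\medskip\noindent\emph{Step 4: the contradiction.}
The affine isometries $f\mapsto h_x-h_0+f\circ\tau_x$ of $L^2(\nu)$ preserve the bounded set $\{h_y-h_0:y\in\Z^d\}$. They therefore fix its circumcentre, which we call $-u$. This means that $h_x-h_0=u\circ\tau_x-u$ for all $x$. By the mean ergodic theorem, the average of $h$ over $B_n$ converges in $L^2$ to $h_0-u+\bar u$, where $\bar u$ is translation invariant. Thus $W_n$ converges in $L^2(\nu)$ to
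\[
W=\exp\big[\tfrac{2\pi i}3(h_0-u+\bar u)\big],
\]
and $W$ is translation invariant.

Letting $R\to\infty$ in \eqref{eq:Y} now gives $\|W-W\circ\omega\|_2\le2\|W-W_n\|_2$ for every $n$. So $W=W\circ\omega$ almost surely, for each transposition $\omega$. It follows that $W(c+1)=W(c)$ almost surely. Since $|W|=1$, this contradicts \eqref{eq:rotate}. \qed

\section{Extension to Lipschitz surfaces}\label{sec:lip}

In this section we prove Theorem~\ref{thm:lip}. We use the monotonicity of the heights themselves, and work with the maximal state in a slab. A weak quadratic potential keeps the surface away from the walls.

For an integer $H\ge1$ and a finite set $\Lambda$, let $\nu^H_\Lambda$ be the law on Lipschitz functions with $|\varphi_x|\le H$ and $\varphi=H$ off $\Lambda$ whose density is
\[
\frac1{Z^H_\Lambda}\exp\Big[-\frac1H\sum_{x\in\Lambda}\varphi_x^2\Big]
\]
with respect to Lebesgue or counting measure. The kernel $\mathbf 1(|a-b|\le1)$ satisfies the FKG lattice condition, so the model is monotone in its boundary values. Hence $\nu^H_\Lambda$ decreases with $\Lambda$ to a limit $\nu^H$. As in Lemma~\ref{lem:Q}, this limit is stationary and reflection positive.

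For a finite set $\Delta\ni0$ and $y\notin\Delta$, monotonicity gives
\[
\nu^H[\varphi_0(\varphi_y+H)]\le\nu^H_\Delta[\varphi_0]\;\nu^H[\varphi_y+H].
\]
It follows that $\limsup_{y\to\infty}\Cov(\varphi_0,\varphi_y)\le0$. So \eqref{eq:poincare} applies, and
\begin{equation}\label{eq:varlip}
\Var_{\nu^H}(\varphi_0)\le C\qquad\text{for all }H .
\end{equation}

\begin{lemma}\label{lem:entropy}
For real heights and $0<\delta<1$,
\[
\frac1H\,\nu^H[\varphi_0^2]+\log(1/\delta)\;\nu^H\big[\,|\varphi_0-\varphi_{e_1}|>1-\delta\,\big]\le3 .
\]
For heights in $M^{-1}\Z$, we have $\nu^H[\varphi_0^2]\le H\log(2M+1)$.
\end{lemma}

\begin{proof}
Take $\Lambda=B_n$ and real heights. Put $\psi_x=\max\{0,H-\frac12\dist(x,\Lambda^c)\}$. Every configuration with $\psi-\frac12\le\varphi\le\psi$ on $\Lambda$ is allowed. Therefore
\[
\log Z^H_\Lambda\ge-(\log2+\tfrac14)|\Lambda|-O_H(n^{d-1}).
\]
Let $N$ be the number of $x\in\Lambda$ with $|\varphi_x-\varphi_{x+e_1}|>1-\delta$. We bound the integral of $\delta^{-N}$ over the allowed configurations by keeping only the constraints $|\varphi_x-\varphi_{x+e_1}|\le1$ for $x\in\Lambda$, and integrating along the lines in direction $e_1$. Each vertex contributes a factor of at most $4$. By Jensen's inequality,
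\[
\nu^H_\Lambda\Big[\frac1H\sum_{x\in\Lambda}\varphi_x^2+N\log\frac1\delta\Big]\le|\Lambda|\log4-\log Z^H_\Lambda .
\]
Divide by $|\Lambda|$ and let $n\to\infty$. The spatial averages of $\nu^H_\Lambda$ converge weakly to $\nu^H$, and the first claim follows.

For discrete heights, omit $N$. There are at most $(2M+1)^{|\Lambda|}$ configurations, and the single configuration $\max\{0,H-\dist(x,\Lambda^c)\}$ gives $\log Z^H_\Lambda\ge-O_H(n^{d-1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Let $a_H$ be an integer nearest to $\nu^H[\varphi_0]$. By \eqref{eq:varlip}, the laws of $\varphi-a_H$ are tight. Any subsequential limit $\nu$ is translation invariant and has $\Var_\nu(\varphi_0)\le C$. By a diagonal argument, $\nu$ is also a weak limit of the recentred finite-volume measures.

By Lemma~\ref{lem:entropy}, $a_H=O(\sqrt H)$. After recentring, the walls are at $\pm H-a_H$ and recede to $\pm\infty$. The potential becomes $(\varphi^2+2a_H\varphi)/H$ up to a constant, and tends to zero locally uniformly. For discrete heights this shows that $\nu$ is a Gibbs measure.

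For real heights, Lemma~\ref{lem:entropy} also shows that $\nu$-almost surely every gradient has modulus strictly less than one. Given a finite set, consider the boundary values that admit an extension satisfying all the constraints strictly. They form an open set of full $\nu$-measure. On this set the uniform law on extensions depends continuously on the boundary values, and the finite-volume conditional laws converge to it locally uniformly. So the Gibbs property passes to the limit.
\end{proof}

\section{Rigidity of the Ising interface}\label{sec:ising}

We now prove Theorem~\ref{thm:ising}. We regard the vertical columns of spins as the variables of a nearest-neighbour model on $\Z^{d-1}$, and apply Theorem~\ref{thm:poincare} in dimension $d-1\ge3$. We use Bodineau's theorem \cite{Bod}: for $\beta>\beta_c$, every translation-invariant Gibbs state of the Ising model is a mixture of the plus and minus states. We also use the following inequality for reflected spins, which is of the type introduced in \cite{vB,MMS}.

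Write $\bar x=(y,1-z)$ for $x=(y,z)$. For $z\ge1$ put $q_x=\frac12(\sigma_x-\sigma_{\bar x})$ and $t_x=\frac12(\sigma_x+\sigma_{\bar x})$.

\begin{lemma}\label{lem:fold}
Consider the Ising model on a finite set that is symmetric under $x\mapsto\bar x$. Suppose that the external fields, including those due to boundary spins, satisfy $g_x\ge|g_{\bar x}|$ for $z\ge1$. Then $\langle q_xq_{x'}\rangle\ge\langle q_x\rangle\langle q_{x'}\rangle$.
\end{lemma}

\begin{proof}
Condition on the set $\mathcal S=\{q\ne0\}$. Then $q$ on $\mathcal S$ and $t$ on its complement are independent Ising ferromagnets, with nonnegative fields $g_x-g_{\bar x}$ and $g_x+g_{\bar x}$. Adding a vertex to such a ferromagnet multiplies its partition function by twice the expected hyperbolic cosine of the local field. By Griffiths' inequalities, this factor increases with the vertex set. The edges $\{x,\bar x\}$ contribute factors that depend only on whether $x\in\mathcal S$. So the law of $\mathcal S$ satisfies the FKG lattice condition.

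By Griffiths' inequalities again, the conditional covariance of $q_x$ and $q_{x'}$ is nonnegative, and their conditional means increase with $\mathcal S$. The claim follows from the FKG inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
\emph{Step 1: an interface held by a weak field.}
For an integer $H\ge1$, consider the external field
\[
g(z)=\frac{z-\frac12}H\ \text{ for }-H<z\le H,\qquad g(z)=+\infty\ \text{ for }z>H,\qquad g(z)=-\infty\ \text{ for }z\le-H .
\]
Let $\nu^+_H$ and $\nu^-_H$ be the maximal and minimal Gibbs states of the resulting model in a slab. Let $m^\pm_H(z)$ be their magnetizations at height $z$. Since $g(1-z)=-g(z)$,
\begin{equation}\label{eq:flip}
m^-_H(z)=-m^+_H(1-z).
\end{equation}

The pressure of the slab with field $g+\delta$ is convex in $\delta$, and the Gibbs state is unique wherever the pressure is differentiable \cite{LML}. Choose such a $\delta$ in $(0,1/H)$. Then $g\le g+\delta\le g(\cdot+1)$. By monotonicity in the field, $\nu^+_H$ is dominated by the unique state for $g+\delta$, and that state is dominated by the minimal state for $g(\cdot+1)$. The latter is a translate of $\nu^-_H$. Thus
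\[
m^+_H(z)\le m^-_H(z+1)\le m^+_H(z+1),
\]
and under $\nu^+_H$ the field $(\sigma_{(y,z)})$ is stochastically dominated by $(\sigma_{(y,z+1)})$. Taking $z=0$ and using \eqref{eq:flip}, we obtain
\begin{equation}\label{eq:sign}
m^+_H(0)\le0\le m^+_H(1).
\end{equation}

\emph{Step 2: the interface survives the removal of the field.}
The state $\nu^+_H$ is the limit of the states with plus lateral boundary conditions, along any sequence of horizontal domains. As a field of columns on $\Z^{d-1}$, it is therefore stationary, mixing and, by Lemma~\ref{lem:RP}, reflection positive. Applying \eqref{eq:poincare} to $X_y=\frac1\ell\sum_{z=1}^\ell\sigma_{(y,z)}$ gives
\begin{equation}\label{eq:column}
\Var(X_0)\le C\,\E[(X_0-X_{e_1})^2]\qquad\text{for all }\ell\ge1 .
\end{equation}

Let $\nu$ be a subsequential limit of $\nu^+_H$ as $H\to\infty$. It is a zero-field Gibbs state on $\Z^d$, invariant under horizontal translations. It inherits \eqref{eq:sign}, \eqref{eq:column} and the stochastic domination. In particular its magnetization profile $m$ is nondecreasing.

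Suppose that $m$ is constant. Then $m\equiv0$ by \eqref{eq:sign}. Two stochastically ordered spin fields with equal means have the same law, so $\nu$ is translation invariant. By Bodineau's theorem it is the equal mixture of the plus and minus states. These are mixing, with magnetizations $\pm m^*\ne0$. As $\ell\to\infty$, the left side of \eqref{eq:column} then tends to $(m^*)^2$ and the right side tends to $0$. This is a contradiction. Hence there is $z_0\ge1$ with
\[
\kappa:=\tfrac12\big(m(z_0)-m(1-z_0)\big)>0 .
\]

\emph{Step 3: comparison with Dobrushin's boundary condition.}
Fix a finite symmetric set $\Lambda$ and a vertex $x=(y,z_0)\in\Lambda$. (For $x\notin\Lambda$ the claim is trivial.) Take $H$ so large that the slab contains $\Lambda$. The finite-volume approximations of $\nu^+_H$ satisfy the hypothesis of Lemma~\ref{lem:fold}.

At the sites $x'\notin\Lambda$ of the upper half-space, increase $g_{x'}-g_{\bar x'}$ to infinity while keeping $g_{x'}+g_{\bar x'}$ fixed. By Lemma~\ref{lem:fold}, this can only increase $\langle q_x\rangle$. In the limit it imposes Dobrushin's boundary condition outside $\Lambda$. So $\nu^+_H[q_x]$ is at most the expectation of $q_x$ in $\Lambda$ with that boundary condition and the field $g$. As $H\to\infty$ the field vanishes on $\Lambda$, and we obtain
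\[
\kappa=\nu[q_x]\le\langle q_x\rangle^\pm_{\Lambda,\beta}=\langle\sigma_x\rangle^\pm_{\Lambda,\beta}=-\langle\sigma_{\bar x}\rangle^\pm_{\Lambda,\beta}.\qedhere
\]
\end{proof}

\appendix
\section{Appendix: the spectral representation}

We prove Proposition~\ref{prop:spec} by the standard construction of a transfer operator from reflection positivity.

Let $\theta$ be the reflection in $\{v\cdot x=0\}$, and let $\mathbb H=\{x\in\Z^d:v\cdot x\ge0\}$. By \eqref{eq:adm}, the form
\[
(f,g)=\sum_{x,y\in\mathbb H}f(x)\overline{g(y)}\,G(x-\theta y)
\]
is positive semidefinite on finitely supported functions. For $a\in\mathbb H$ define $T_a\delta_x=\delta_{x+a}$, and put $a^*=-\theta a\in\mathbb H$. Then $(T_af,g)=(f,T_{a^*}g)$.

The operator $A=T_{a+a^*}$ is symmetric. Iterating the Cauchy--Schwarz inequality gives
\[
\|T_af\|^2=(Af,f)\le\|f\|^{2-2^{1-n}}\,(A^{2^n}f,f)^{2^{-n}}\qquad\text{for all }n\ge1 .
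\]
Since $|G|\le G(0)$, the quantity $(A^{2^n}f,f)$ is bounded uniformly in $n$. Hence $\|T_af\|\le\|f\|$. After taking the quotient by the null space and completing, the $T_a$ become commuting normal contractions on a Hilbert space. They are unitary when $v\cdot a=0$.

Let $a_1,\dots,a_{d-1}$ be a basis of the lattice $v^\perp\cap\Z^d$, and let $e\in\Z^d$ satisfy $v\cdot e=1$. Consider the joint spectral measure of $T_{a_1},\dots,T_{a_{d-1}},T_e$ in the vector $\delta_0$. It is carried by points $(u_1,\dots,u_{d-1},w)$ with $|u_j|=1$ and $|w|\le1$. To such a point associate the unique $q\in v^\perp$ with $q\cdot a_j\in(-\pi,\pi]$ and $e^{iq\cdot a_j}=u_j$ for all $j$.

The vector $e^*-e$ lies in $v^\perp\cap\Z^d$, and $T_e^*=T_eT_{e^*-e}$. Since $q\cdot e^*=-q\cdot e$, this gives $\bar w=we^{-2iq\cdot e}$ almost everywhere. So $\lambda=we^{-iq\cdot e}$ lies in $[-1,1]$. Let $m$ be the image of the joint spectral measure in the variables $(\lambda,q)$.

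Every $x\in\mathbb H$ can be written as $(v\cdot x)e+a$ with $a\in v^\perp\cap\Z^d$. Therefore
\[
G(x)=(T_x\delta_0,\delta_0)=\int\lambda^{v\cdot x}e^{iq\cdot x}\,m(d\lambda,dq).
\]
For $x\notin\mathbb H$, the formula \eqref{eq:spec} follows from $G(x)=G(\theta x)$ and $q\cdot\theta x=q\cdot x$. \qed

\end{document}
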